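# On the automorphy of discrete series for symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every discrete series representation of a semisimple symmetric space $G_0/H_0$, with $G_0$ connected and linear, occurs in $L^2(\Gamma\backslash G_0)$ for some cocompact arithmetic lattice $\Gamma$. Exceptional groups and singular infinitesimal characters are included. The proof uses two tools. The first is a congruence modulo 2 for stable automorphic multiplicities along chains of endoscopic groups. The second is a multiplicity one property of these representations within their packets.

**Contents.** 1. Introduction. 2. Discrete series and their packets. 3. Dual data and a global parameter. 4. Trace formulas. 5. The smallest auxiliary group. 6. A congruence and its application.

## 1. Introduction

Our aim is to show that the discrete series of a semisimple symmetric space is automorphic. Let $G_0$ be a connected semisimple Lie group with a faithful finite-dimensional representation. Let $H_0$ be an open subgroup of the fixed points of an involution $\sigma$. We prove that each irreducible subrepresentation of $L^2(G_0/H_0)$ is a subrepresentation of $L^2(\Gamma\backslash G_0)$ for some cocompact arithmetic lattice $\Gamma$; see Theorem 6.3.

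These representations were constructed by Flensted-Jensen [FJ] and classified by Oshima and Matsuki [OM]. They are derived functor modules in the fair range [Vo88]. Burger, Li and Sarnak [BLS] showed that they lie in the *closure* of the automorphic spectrum, which yields an actual occurrence for isolated representations. Occurrence was obtained by Tong and Wang [TW] under a regularity hypothesis, and by Li [Li] for many cohomological representations of classical groups. For classical groups, Mœglin and Renard [MR] place these discrete series in explicit Arthur packets, which connects the question with [Ar13].

The general case is harder. The representations may be nontempered, need not be isolated, and may have singular infinitesimal character, in which case they have no cohomology. For exceptional groups there is no classification of the automorphic spectrum to appeal to.

Our first tool is a congruence. We attach to the representation a Levi group $L$ and an elementary abelian 2-group $S$ in the dual group. Subgroups of $S$ define iterated endoscopic groups, of the kind used in [Fe]. The smallest of them differs from $L$ only by factors of type $A_1$, and there the relevant spectrum can be computed. The obstacle to transferring it upward is that unknown stable contributions might cancel it. But the known contribution has denominator $|S|$, while characters at compact $p$-adic elements are algebraic integers. This rules out cancellation modulo 2; see Proposition 6.1. The congruence is reminiscent of the Smith theory of [TV], although that method is not used.

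A congruence modulo 2 detects only constituents of odd multiplicity. Our second tool, Proposition 2.4, shows that a discrete series representation occurs exactly once in the appropriate singular analogue of an Adams–Johnson packet [AJ]. The proof follows Vogan's use of differential operators [Vo88], supplemented by a result of Chuang and Rouquier [CR].

We begin in Part 2 with this local statement. Part 3 constructs the global parameter and the auxiliary groups. Part 4 treats their trace formulas. Only strongly regular elliptic terms appear, so the weighted fundamental lemma is not needed. Part 5 deals with the smallest group, and Part 6 concludes. The lattice depends on the representation, and we make no claim for a prescribed commensurability class.

## 2. Discrete series and their packets

This part fixes notation and proves the multiplicity one property.

### 2.1 Data for discrete series

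Let $G$ be the simply connected real algebraic group with the Lie algebra of $G_0$. Then $G(\mathbb R)$ is a finite cover of $G_0$. Pulling back, we may assume that $G_0=G(\mathbb R)$ and that $H_0$ is connected. Let $\theta$ be a Cartan involution commuting with $\sigma$, and write $\mathfrak g=\mathfrak k+\mathfrak p$ for the complexified Cartan decomposition. The group $K=G(\mathbb C)^\theta$ is connected.

We use the following description [OM, Vo88]; see also [MR, Section 2]. If there is a discrete series, then $\mathfrak g^{-\sigma}$ has a Cartan subspace $\mathfrak t\subset\mathfrak k$ defined over $\mathbb R$. Let $L$ be its centralizer. Each discrete series representation is a module $A_{\mathfrak q}(\lambda)$, where:

- $\mathfrak q=\mathfrak l+\mathfrak u$ is a $\theta$-stable parabolic subalgebra;
- $\lambda\in\mathfrak t^*$ is the differential of a unitary character of $L(\mathbb R)$;
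- $\nu=\lambda+\rho_{\mathfrak u}\in\mathfrak t^*$ is strictly positive on the roots of $\mathfrak u$.

Choose a $\sigma$-stable and $\theta$-stable fundamental maximal torus of $L$, and a $\theta$-stable Borel subalgebra of $\mathfrak q$ containing it. This is a fundamental pair in the sense of [Sh15, Section 2.2]. Write $X,\Phi,\Delta,W$ for the weight lattice, roots, simple roots and Weyl group, with a subscript for subgroups. Then $\theta$ preserves $\Delta$ and $\Delta_L$ and fixes $\mathfrak t^*$ pointwise. Complex conjugation acts on $X$ by $-\theta$.

The lattice $X_L$ of weights orthogonal to $\Phi_L$ has a basis of fundamental weights permuted by $\theta$. Hence $(L/L_{der})(\mathbb R)$ is a product of copies of $U(1)$ and $\mathbb C^\times$. It follows that $2\lambda\in X_L^\theta$, and that $\lambda\in X_L$ if $\theta$ is trivial on $X$. The infinitesimal character is $\Lambda=\nu+\rho_L$.

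The *restricted roots* are the roots of $\mathfrak t$. The set $\Delta-\Delta_L$ consists of the white nodes of the Satake diagram of $\sigma$. We use Cartan's labels for the complex pair $(\mathfrak g,\sigma)$.

### 2.2 Packets

Let $\mathcal X$ be the variety of conjugates of $\mathfrak q$, let $\mathcal D$ be the sheaf of twisted differential operators attached to $\lambda$, and put $\mathcal U=H^0(\mathcal X,\mathcal D)$. The closed $K$-orbits $Y$ on $\mathcal X$ consist of the $\theta$-stable parabolic subalgebras. Their stabilizers are connected, and each supports a unique simple equivariant $\mathcal D$-module. Its sections form the derived functor module for $Y$, written $A_Y(\nu)$ [HMSW, Os].

Since $\nu$ is dominant, $A_Y(\nu)$ is unitary [Vo84], and $H^0$ is exact on $\mathcal D$-modules [Vo88, Bi]. Thus the nonzero $A_Y(\nu)$ are simple and pairwise inequivalent *as $\mathcal U$-modules*. Put
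$$A(\nu)=\bigoplus_Y A_Y(\nu),$$
and let $Y_0$ be the orbit of $\mathfrak q$.

Each $A_Y(\nu)$ is the value at $\Lambda$ of a coherent family that is antisymmetric under $W_L$. Let $\mu\in X_L$ be dominant, and let $\mathcal F$ be the finite-dimensional representation with lowest weight $-\mu$. Let $\Psi_\mu$ denote tensoring with $\mathcal F$, followed by projection to the infinitesimal character $\Lambda$. The next lemma is Vogan's norm argument [Vo84].

**Lemma 2.1.** *If a coherent family $\Theta$ is antisymmetric under $W_L$, then $\Psi_\mu\Theta(\Lambda+\mu)=\Theta(\Lambda)$.*

*Proof.* The tensor product is the sum of the $\Theta(\Lambda+\mu+\delta)$ over the highest weights $\delta$ of $\mathcal F|_L$. We have
$$|\Lambda+\mu+\delta|^2-|\Lambda|^2=2(\nu,\mu+\delta)+2(\rho_L,\delta)+|\mu+\delta|^2 .$$
Each term is nonnegative, so only $\delta=-\mu$ survives the projection. ∎

### 2.3 Criteria for multiplicity one

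Assume $A_{Y_0}(\nu)\ne0$. We say that $\nu$ has property $(*)$ if $A_{Y_0}(\nu)$ is irreducible and occurs exactly once in $A(\nu)$. Call a restricted root *compact* if its root space lies in $\mathfrak k$.

**Lemma 2.2.** *Property $(*)$ holds if either (i) the Richardson orbit of $\mathfrak q$ has normal closure, or (ii) no simple restricted root is compact. If a simple restricted root is compact, then $\langle\Lambda,\alpha^\vee\rangle\ge1$ for each $\alpha\in\Delta$ restricting to it.*

*Proof.* Consider the real form of $\mathfrak g$ for which $\sigma$ is a Cartan involution. It is stable under $\theta$. A sum of nonzero vectors, one from each of its simple restricted root spaces, is an even nilpotent element with Jacobson–Morozov parabolic $\mathfrak q$ [KR]. Hence the moment map $T^*\mathcal X\to\mathfrak g$ is birational onto its image.

In case (i), $\operatorname{gr}\mathcal U=\mathbb C[T^*\mathcal X]$ is a quotient of $S(\mathfrak g)$. So $U(\mathfrak g)\to\mathcal U$ is surjective, and $(*)$ follows.

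In case (ii), we may choose the root vectors in $\mathfrak p$. Then $\mathfrak u\cap\mathfrak p$ meets the Richardson orbit, and so does the associated variety of $A_{Y_0}$. Any nonzero $\mathfrak g$-submodule generates $A_{Y_0}$ over $\mathcal U$, and so has the same associated variety. The cokernel $C$ of $U(\mathfrak g)\to\mathcal U$ is supported on the boundary of the orbit. Its left annihilator therefore kills no nonzero submodule of $A_{Y_0}$.

If $f:A_Y\to A_{Y_0}$ is $\mathfrak g$-linear, then $a\otimes x\mapsto f(ax)-af(x)$ is a $\mathfrak g$-map $C\otimes_{U(\mathfrak g)}A_Y\to A_{Y_0}$. It must vanish, so $f$ is $\mathcal U$-linear. Since the $A_Y$ are semisimple over $\mathfrak g$, we obtain $(*)$.

Finally, if a simple restricted root is compact, then $Y_0$ is a union of fibres of the projection of $\mathcal X$ attached to that root. The line bundle defined by $\lambda$ must have a nonzero section on such a fibre. Thus $\langle\lambda,\alpha^\vee\rangle\geq0$. ∎

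Suppose next that $W^0\times S_n$ is a standard parabolic subgroup of $W$. Let $\Lambda_0,\dots,\Lambda_n$ be dominant integral weights with stabilizers $W^0\times S_i\times S_{n-i}$. Let $\mathsf E$ be translation from $\Lambda_i$ to $\Lambda_{i+1}$, through a weight whose stabilizer is the intersection of their stabilizers.

**Lemma 2.3.** *If $N$ is an irreducible Harish-Chandra module, then $\mathsf EN$ is zero or has an irreducible head, which determines $N$. If $\mathsf E^2N=0$, then $\mathsf EN$ is zero or irreducible.*

*Proof.* Projective functors are described by completed singular Soergel bimodules [So]; see [BSWW, Section 7]. Under this description, $\mathsf E$ and its adjoint are the bimodules of the $\mathfrak{sl}_2$-categorification by Grassmannians [La], with scalars extended. They therefore define an $\mathfrak{sl}_2$-categorification on Harish-Chandra modules with these generalized infinitesimal characters.

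By [CR, Proposition 5.20], each of the two functors sends a simple object to zero or to an object with simple head and socle. The same proposition shows that $\mathsf EN$ is simple or zero when $\mathsf E^2N=0$. By adjunction, $N$ is the socle of the adjoint functor applied to the head of $\mathsf EN$. ∎

### 2.4 Multiplicity one

**Proposition 2.4.** *Property $(*)$ holds whenever $A_{Y_0}(\nu)\neq0$.*

The irreducibility is Vogan's theorem [Vo88]. We need inequivalence with the constituents of the other $A_Y(\nu)$ as well.

*Proof.* Call a root $\beta$ of $\mathfrak u$ *bad* if $\langle\Lambda,\beta^\vee\rangle<0$. Let $M\supset L$ be the standard Levi group generated by the simple restricted roots that occur in bad roots. Induction from $M$ is in the weakly good range.

Such induction is exact. It takes pairs consisting of a closed $K$-orbit on the flag variety for $M$ and an irreducible module for the corresponding Levi group to irreducible modules or zero, and the nonzero images are distinct. Indeed, these pairs give distinct simple modules on the full flag variety, for one dominant parameter [HMSW; KV, Chapter VIII].

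By induction in stages it suffices to treat the simple factors of $M$ that contain bad roots. These are stable under $\sigma$ and $\theta$. So we may assume that $\mathfrak g$ is simple and that *every simple restricted root occurs in a bad root*. In particular $\Phi_L\neq\emptyset$.

*Types $A$, $B$, $D$.* In types $B$ and $D$ the Richardson orbit has partition $(2k+1,1,\dots,1)$ or $(n,n)$. These orbits, and all orbits in type $A$, have normal closures [KP, Som]. Lemma 2.2(i) applies.

*FII, EIII, EIV.* We check that no simple restricted root is compact. For FII, which has rank one, a compact root would make $\Lambda$ dominant. For EIII we have $|\langle\rho_L,\beta^\vee\rangle|\le2$ on $\mathfrak u$, while Lemma 2.2 makes $\nu$ at least $5/2$ on a compact simple root. For EIV the corresponding bounds are $3$ and $4$. In each case that root could not occur in a bad root. So Lemma 2.2(ii) applies.

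*EVI, EVII, EIX.* Here $\nu$ takes positive integer values on the roots of $\mathfrak u$. For EVI we have $|\langle\rho_L,\beta^\vee\rangle|\leq1$ on $\mathfrak u$, so there are no bad roots.

For the other two, $\Delta_L=\{\alpha_2,\dots,\alpha_5\}$ in Bourbaki's numbering. A bad root restricts to a short root on which $\nu$ is $1$ or $2$. The short restricted roots of height at most two come from $\alpha_1$, $\alpha_6$, $\alpha_1+\alpha_6$ and $\alpha_6+\alpha_7$. This excludes EIX. It leaves only EVII, with $\nu$ taking values $(a,1,1)$ on $(\alpha_1,\alpha_6,\alpha_7)$ and $a\in\{1,2\}$.

For $\nu+\omega_7$ all bad roots lie in $E_6$, so $(*)$ holds there. The dominant conjugates of $\Lambda+\omega_7$ and $\Lambda$ have these values on $\alpha_1,\dots,\alpha_7$:

| | $\Lambda+\omega_7$ | $\Lambda$ |
|---|---|---|
| $a=2$ | $(1,1,0,0,1,1,0)$ | $(1,1,0,0,1,0,1)$ |
| $a=1$ | $(1,0,0,1,0,1,0)$ | $(1,0,0,1,0,0,1)$ |

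In these dominant coordinates, the only weights of the 56-dimensional representation that contribute to $\Psi_{\omega_7}$ are $-\omega_7$ and $-\omega_7+\alpha_7$. A projective functor is determined by its effect on coherent families [BG]. Hence $\Psi_{\omega_7}$ is the functor $\mathsf E$ for $S_3=\langle s_6,s_7\rangle$, respectively $S_4=\langle s_5,s_6,s_7\rangle$.

It carries $A(\nu+\omega_7)$ to $A(\nu)$, and both are semisimple. By Lemma 2.3 it sends distinct constituents to distinct irreducible modules or to zero. So $(*)$ holds for $\nu$.

*CII.* Here
$$\Lambda=(a_1+\tfrac12,a_1-\tfrac12,\dots,a_p+\tfrac12,a_p-\tfrac12;\ m,\dots,1),$$
with $a_i\in\frac12+\mathbb Z$ and $a_1>\dots>a_p>0$. First increase $a_1,\dots,a_{p-1}$ until they are large and far apart. Then the bad roots lie in a Levi group of restricted rank one, and $(*)$ follows from Lemma 2.2, as for FII.

Now lower $a_{p-1}$ to its original value in steps of one, then $a_{p-2}$, and so on. Each step has the form
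$$(x+2,x+1)\to(x+2,x)\to(x+1,x),\qquad x\ge1,$$
and no other pair of coordinates contains $x+1$ or $x+2$. Each arrow is given by tensoring with the standard representation and projecting. It is a functor $\mathsf E$, for the symmetric group on the coordinates having the two values involved.

Lowering instead a coordinate of $(m,\dots,1)$ gives a weight singular for $L$, where the coherent family vanishes. So $\mathsf E$ has the indicated effect on the family, and $\mathsf E^2$ kills the module to which it is applied. By Lemma 2.3 each arrow sends distinct constituents to distinct irreducible modules or to zero. This preserves $(*)$. ∎

## 3. Dual data and a global parameter

We now attach to $(L,\nu)$ a global parameter and a family of quasi-split groups.

### 3.1 A subgroup of the dual group

The dual group $\widehat G$ is adjoint, and $X=X_*(\widehat T)$. The center $Z(\widehat L)=X_L\otimes\mathbb C^\times$ is connected. Put
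$$S=\{s\in Z(\widehat L):s^2=1,\ \theta s=s\},\qquad \widehat J=\operatorname{Cent}(S,\widehat G)^0 .$$
Thus $\Phi_J$ consists of the roots $\alpha$ for which $\alpha^\vee$ is even on $X_L^\theta$.

**Lemma 3.1.** *We have $\Phi_J=\Phi_L\sqcup\{\pm\beta_1,\dots,\pm\beta_k\}$, where the $\beta_i$ lie in $\mathfrak t^*$ and are mutually orthogonal. In a simple factor containing some $\beta_i$, each component of $\Phi_J$ is $\theta$-stable.*

*Proof.* Let $\alpha\in\Phi_J-\Phi_L$. Then $\alpha^\vee$ is even on $X\cap\mathfrak t^*$. This condition is invariant under the restricted Weyl group. So, to show that $\alpha\in\mathfrak t^*$, we may assume that $\alpha$ is a positive root of a Levi subdiagram of restricted rank one.

The sum of the white coefficients of $\alpha^\vee$ is then even. In the rank one diagrams this happens only for AIV, BII, CII and FII, and for exactly one positive root. That root is fixed by $-\sigma$, so it lies in $\mathfrak t^*$.

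For two of the $\beta_i$, both Cartan integers are even, so they are orthogonal. Finally, if $\theta$ is nontrivial on a factor containing a $\beta_i$, the type is AIII, EIII, or DIII of odd rank. Then $\Phi_L$ is irreducible or empty there, or its nodes are fixed by $\theta$. ∎

### 3.2 The parameter

Let $F$ be a real quadratic field with real places $\infty_1,\infty_2$. Choose a totally complex quadratic extension $E/F$, and a quadratic extension $F'/F$ that is complex above $\infty_1$ and real above $\infty_2$. Put $E'=EF'$. We require that the places above 2 split in $E'$, and that some finite place have local degree four.

Write $\Omega=\operatorname{Gal}(E'/F)=\langle\iota,\theta\rangle$, where $\iota$ fixes $F'$ and $\theta$ fixes $E$. Let $\epsilon$ be the character of $E/F$, and $U_E$ its norm one torus. Let $\Omega$ act on $X$, with $\iota=-1$ and $\theta$ as before. This defines $F$-tori $T$ and $D$ with character groups $X$ and $X_L$. It also defines a quasi-split simply connected group $G^*$ containing $T$, with ${}^LG=\widehat G\rtimes\Omega$. At $\infty_1$ the group $G^*$ is an inner form of $G$, and at $\infty_2$ it is an inner form of the compact group.

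Put $\xi=2\rho_{\mathfrak u}\in X_L^\theta$. Its stabilizer in $W$ is $W_L$. Let $n$ be the Tits representative of $w_Lw_0$, and put $j=n\rtimes\iota$. Then $j$ commutes with $\theta$, preserves the pinning of $\widehat L$, and inverts $Z(\widehat L)$. Also $j^2=\xi(-1)$. This is the computation of [Sh15, Section 5.4]; see also [LS, Lemma 2.1.A]. Put
$$\mathcal L=Z(\widehat L)\langle j,\theta\rangle .$$
The invariants of $\mathcal L$ in $Z(\widehat L)$ form the group $S$.

Choose a Hecke character $\mu_E$ of $E$ that restricts to $\epsilon$, has archimedean components $z/|z|$, and is unramified above 2. The map $\xi\circ\mu_E$, together with $j$ and $\theta$, defines a homomorphism $W_F\to\mathcal L$ over $\Omega$.

Twist it by a unitary Hecke character of $D$ with differential $\lambda$ at $\infty_1$, trivial at $\infty_2$, and unramified above 2. Such a character exists by Chevalley's theorem on units [Ch]. Indeed, the square of the prescribed archimedean character factors through $2\lambda:D\to U_E$, so it has finite order on the units.

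Call the result $\varphi_0:W_F\to\mathcal L$. On $\mathbb C^\times$ it is $(z/\bar z)^\nu$ at $\infty_1$ and $(z/\bar z)^{\rho_{\mathfrak u}}$ at $\infty_2$. In Section 4.1 we will twist it once more, by a character of finite order.

### 3.3 Auxiliary groups

For a subgroup $R\subset S$, put $\widehat M=\operatorname{Cent}(R,\widehat G)^0$ and $\mathcal M=\widehat M\mathcal L$. Let $M$ be the corresponding quasi-split $F$-group. We may enlarge $R$ so that $R=Z(\widehat M)^\Omega$, since the latter group lies in $S$. The extreme cases are $M=G^*$ and $M=J$.

Because $\Omega$ is a decomposition group, $\ker^1(F,Z(\widehat M))$ is trivial. So the Tamagawa number of $M$ is $|R|$. Each $\kappa\in S/R$ defines an elliptic endoscopic group $H_\kappa$ for $M$. It is the member of the family attached to $\langle R,\kappa\rangle$, and we write $R_\kappa=Z(\widehat H_\kappa)^\Omega$.

Along each of the finitely many chains descending from $G^*$, we fix successive $z$-pairs [KS, Section 2.2], split by $E'$ and with bounded embeddings. After twisting by a Hecke character, we may assume that they are unramified above 2. Functions and representations on $M$ will mean those on its $z$-extension $M_1$ with the prescribed central character. Their parameters take values in $\mathcal M$.

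We use the transfer factors $\Delta_0$ of [LS] defined by an $F$-pinning, which satisfy the product formula. Test functions are regarded as measures.

### 3.4 Restriction from $GL(2)$

Let $l$ be the number of $F$-simple factors $PGL(2)$ of $J_{ad}$. We choose $J_1$ so that its map to $PGL(2)^l$ lifts to $GL(2)^l$. Then $J_1$ is the kernel of a homomorphism
$$J^+=GL(2)^l\times\big(J_1/SL(2)^l\big)\longrightarrow\mathbb G_m^l$$
that is the determinant on the first factor. A *twist* of a representation of $J^+$ will mean a twist by a Hecke character of $\mathbb G_m^l$.

Suppose that $\widehat L'\subset\widehat J$ is obtained by omitting some of the $PGL(2)$ factors. Let $\varphi':W_F\to\mathcal J$ be bounded, preserve the pinning of $\widehat L'_{der}$, and be irreducible and dihedral on the omitted factors. A lift of $\varphi'$ to ${}^LJ^+$ exists and is unique up to twist. It defines a discrete automorphic representation $\Pi^+(\varphi')$, one-dimensional on the factors from $L'$ and dihedral on the others. Its Satake parameters map to $q_v^{\rho_{L'}}\varphi'(\mathrm{Fr}_v)$. This applies to $\varphi_0$, with $L'=L$.

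**Lemma 3.2.** *(i) The discrete spectrum of $J_1$ is spanned by restrictions of discrete automorphic forms on $J^+$. Representations that are not twists of each other give orthogonal spaces.*

*(ii) Suppose that $\varphi'$ takes values in $\mathcal L$, and that $\varphi'(W_{E'})$ has centralizer $\widehat L$ in $\widehat G$. Then restriction of forms is injective on $\Pi^+(\varphi')$.*

*Proof.* We argue as in [LL, Section 6]. Let $Z$ be the center of $GL(2)^l$. An element of $F$ that is everywhere locally a square is a square. Hence forms extend from $J_1(\mathbb A)$ to $J^+(F)Z(\mathbb A)J_1(\mathbb A)$, and the quotient of $J^+(\mathbb A)$ by this group is compact and abelian.

Fourier inversion on this quotient gives (i). It also gives injectivity for any representation that has no nontrivial self-twist.

In (ii), the centralizer in $\widehat J$ of $\varphi'$ and $\widehat L_{der}$ is $S$, which is central. The same centrality holds in $\widehat J_1$, since the kernel of $J_1\to J$ is an induced torus. An element conjugating a lift of $\varphi'$ to one of its twists is therefore central in $\widehat J^+$. The Galois action on the factors $GL(2)$ is trivial, so the twist is trivial. ∎

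### 3.5 Real transfer modulo 2

Extend the 2-adic valuation to $\mathbb C$, with valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Congruences will be modulo $\mathfrak m$. Roots of unity of 2-power order are congruent to 1, and so are half-integral powers of odd positive integers. Virtual characters are compared coefficientwise in the basis of irreducible characters, or equivalently in the basis of standard characters.

For a Langlands parameter $\phi$ of $M(F_\infty)$, let $\mathrm{St}^M_\phi$ be the sum of the standard characters in its packet. These form a basis of the stable virtual characters [ABV, Chapter 18].

Let $\mathrm{Trans}$ denote the dual of endoscopic transfer. By Shelstad's character identities [Sh08] and parabolic induction, $\mathrm{Trans}\,\mathrm{St}^H_\phi$ involves exactly the standard characters in $\mathrm{St}^M_\phi$, with fourth roots of unity as coefficients. Hence
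$$\mathrm{Trans}\,\mathrm{St}^H_\phi\equiv\mathrm{St}^M_\phi.\tag{3.1}$$
The same holds for transfer to an inner form, with $\mathrm{St}_\phi=0$ for irrelevant $\phi$ [Sh79].

Let $\Theta^J=\sum n_\phi\mathrm{St}^J_\phi$ be the character of the restriction of $\Pi^+(\varphi_0)_\infty$ to $J_1(F_\infty)$. The formal sum $\sum n_\phi\phi$ of parameters in $\mathcal J$ does not depend on the $z$-pair. Define
$$\Theta^M=\sum n_\phi\mathrm{St}^M_\phi .$$
Define $\Theta^G$ in the same way, for the inner form that is $G$ at $\infty_1$ and compact at $\infty_2$. By (3.1), $\mathrm{Trans}\,\Theta^{H_\kappa}\equiv\Theta^M$.

**Lemma 3.3.** $\Theta^G\equiv A(\nu)\otimes\mathbf 1$.

*Proof.* We work at $\infty_1$. The place $\infty_2$ is the special case of a compact group with $\lambda=0$.

The character $\Theta^J$ belongs to a coherent family, finite-dimensional on the factors from $L$ and of discrete series type on the others. This family is antisymmetric under $W_L$. Transfer commutes with tensoring by a finite-dimensional representation of $G$, and with projection to an infinitesimal character of $G$. By (3.1), the passage from $J$ to $G$ therefore commutes modulo 2 with translation functors. By Lemma 2.1 we may assume that $\Lambda$ is dominant and regular.

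Zuckerman's formula for a one-dimensional representation expresses $\Theta^J$ as a sum of characters $\pm\mathrm{St}_\phi$, one for each involution in $W_L\theta$. For $G$, the standard modules in such a term come from $K$-orbits of Borel subalgebras $\mathfrak b$ for which $\mathfrak b$ and $\theta\mathfrak b$ have that relative position [HMSW, Vo83]. Such a $\mathfrak b$ lies in a $\theta$-stable conjugate of $\mathfrak q$. So every constituent of $\Theta^G$ is supported over some closed orbit $Y\subset\mathcal X$.

Translation to the wall of $\alpha\in\Delta_L$ kills $\Theta^J$, and so kills $\Theta^G$ modulo 2. It sends the irreducible modules that it does not kill to distinct irreducible modules. Hence each constituent with odd coefficient has all of $\Delta_L$ in its $\tau$-invariant. Its $\mathcal D$-module is then pulled back from $\mathcal X$, so it is some $A_Y(\nu)$. Thus $\Theta^G\equiv\sum b_YA_Y(\nu)$.

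The term for the involution $\theta$ contains the standard module of each closed orbit on the full flag variety, with coefficient $\pm1$. The expansion of $A_Y(\nu)$ contains, with coefficient $\pm1$, exactly those among them that lie over $Y$. So every $b_Y$ is odd. ∎

## 4. Trace formulas

We choose test functions for which only the groups of Section 3.3 appear in the stabilization.

### 4.1 Places and tori

Choose distinct odd places $p_0,p_1,p_2$ at which all the data so far are unramified. We require Frobenius $\iota$ at $p_1$ and $p_2$. At $p_0$ we require Frobenius $\theta$ and residue cardinality $q$ prime to $|W|$.

Let $V_0$ be a finite set of odd finite places containing these three. We take it so large that, outside $V_0$, all data are unramified and the fundamental lemma holds for the spherical Hecke algebras, with the factors $\Delta_0$ [Ng, Wa, Ha]. The places above 2 need not be included. There the groups are split, the lemma holds up to a constant by [Ha], and the constant is seen to be 1 on the split torus.

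Up to the degree $|W||\Omega|$, only finitely many Galois extensions of $F$ are unramified outside $V_0$. For each of them that is not contained in $E'$, choose an odd place outside $V_0$ that splits completely in $E'$ but not in that extension. Let $V$ be the union of $V_0$ and these places.

For $v\in V-\{p_0\}$ put $T_v=T/F_v$. To define $T_{p_0}$, let $w_c$ be a Coxeter element of $W_L$. Both $\theta w_c\theta^{-1}$ and $w_c^q$ are conjugate to $w_c$ in $W_L$. So some element of $W_L\theta$ conjugates $w_c$ to $w_c^q$. Let Frobenius act on $X$ by that element, and let a generator of tame inertia act by $w_c$. In all cases $\xi$ defines a homomorphism $T_v\to U_E$ over $F_v$.

Let $\mathcal E_v(M)$ be the set of cosets $W_Mw$ that conjugate the Galois action for $T_v$ into $W_M\rtimes\Omega$. Since $M$ is quasi-split, each coset gives a stable class of embeddings $e:T_v\to M$. *At $p_0$ we retain only the identity coset.*

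Let $T_v^+\subset T_v(F_v)$ be an open pro-$q_v$ subgroup, so small that it lifts to all our $z$-extensions. We also require it to be killed by their central characters, by the characters $\Delta_2$ in the transfer factors, and by the characters of tori attached to $\varphi_0$. Only finitely many characters are involved. Choose an open coset $t_vC_v\subset T_v^+$ of strongly $G^*$-regular elements, no two of which are conjugate under $W$.

Finally choose a Hecke character $\eta$ of $U_E$, of finite order, trivial at infinity and unramified outside $V$, such that:

> for $v\in V$ and each $\xi'\ne\xi$ in $W\xi$ that defines a homomorphism $T_v\to U_E$ over $F_v$, the character $\eta_v\circ(\xi'-\xi)$ is nontrivial on $C_v$. (4.1)

It suffices that each $\eta_v$ have large conductor. This is possible because $U_E$ has finitely many global units.

Let $\varphi$ be the twist of $\varphi_0$ by the character $\eta\circ\xi$ of $D$. Its archimedean components are those of $\varphi_0$. Put
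$$c_v=q_v^{\rho_L}\varphi(\mathrm{Fr}_v)\in{}^LG,\qquad v\notin V .$$

### 4.2 Test functions

Call $f_V=\prod_{v\in V}f_v$ *admissible* for $M$ if each $f_v$ is supported on the conjugates of the sets $e(t_vC_v)$ and satisfies
$$\operatorname{tr}\pi(f_v)=\sum_{e\in\mathcal E_v(M)}\int_{t_vC_v}\Theta_\pi(e(t))\,h_e(t)\,dt\qquad\text{for all }\pi .$$
Here $dt$ is the invariant probability measure, and $h_e$ is a locally constant function with values in $\mathcal O$ such that
$$h_e(t)\equiv\eta_v(\xi(t))^{-1}.$$
Such functions exist by the Weyl integration formula. Any representative of each stable class of embeddings is allowed.

**Lemma 4.1.** *If $f_V$ is admissible, then $\operatorname{tr}\pi(f_v)\in\mathcal O$ for every irreducible $\pi$. Moreover $f_V$ has a transfer to $H_\kappa$ that becomes admissible after we discard, at $p_0$, the cosets other than the identity.*

*Proof.* At a compact regular element, $\Theta_\pi$ is the trace of an operator of finite order on the vectors fixed by a small open subgroup. It is therefore an algebraic integer. Averaging over $C_v$ introduces only odd denominators.

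Transfer replaces the term for $e$ by the terms for the $e'\in\mathcal E_v(H_\kappa)$ lying over it. The function $h_{e'}$ is $h_e$ multiplied by $\Delta_0$ and by a ratio of Weyl discriminants. Choose $\chi$-data of 2-power order. Then $\Delta_I,\Delta_{II},\Delta_1$ are roots of unity of 2-power order, $\Delta_2=1$ on $T_v^+$, and the remaining factors are half-integral powers of $q_v$. Thus $h_{e'}\equiv h_e$. ∎

### 4.3 Stabilization

Let $f=f_\infty f_Vf^V$, with $f_\infty$ an arbitrary element of the Hecke algebra, $f_V$ admissible, and $f^V$ spherical. Let $I^M(f)$ be the strongly regular elliptic part of the trace formula for $M$. Put
$$ST^M(f)=|R|\sum_\gamma SO_\gamma(f),$$
the sum being over strongly regular elliptic stable classes.

Let $f^\kappa$ be the transfer of $f$ to $H_\kappa$, modified at $p_0$ as in Lemma 4.1. At infinity it may be taken in the Hecke algebra [MW, IV.3.4].

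**Lemma 4.2.**
$$I^M(f)=\sum_{\kappa\in S/R}\frac{|R|}{|R_\kappa|}\,ST^{H_\kappa}(f^\kappa).\tag{4.2}$$

*Proof.* By [Ko, Section 9] and the vanishing of $\ker^1$,
$$I^M(f)=|R|\sum_\gamma\ \sum_{\kappa\in\widehat T_\gamma^{\,\mathrm{Gal}}/R}O^\kappa_\gamma(f).$$
A contributing $\gamma$ is stably conjugate at $p_0$ to a unique element of $t_{p_0}C_{p_0}$. This identifies $\widehat T_\gamma$ with $\widehat T$. Suppose that $O^\kappa_\gamma(f)\ne0$, and let $H$ be the endoscopic group defined by $(\gamma,\kappa)$.

The group $H$ is unramified outside $V$ by [Ko, Proposition 7.5]. It is split at the places of $V-V_0$, since $T_\gamma$ is split there. By the choice of $V$, it splits over $E'$.

As $E'$ is unramified at $p_0$, inertia there acts through $W_H$. Thus $w_c\in W_H$, and so $w_c$ fixes a lift of $\kappa$ to the simply connected cover of $\widehat G$. In that group the simple coroots form a basis of the cocharacter lattice. A product of distinct simple reflections can therefore fix an element only if each of the corresponding roots is trivial on it. Hence $\kappa\in Z(\widehat L)$.

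Frobenius at $p_0$ now gives $\theta\kappa=\kappa$. Frobenius at $p_1$ acts by $-1$, so $\kappa^2=1$. Thus $\kappa\in S$. These two Frobenius elements generate $\Omega$ and act, modulo $W_H$, as $\theta$ and $-1$. So the endoscopic datum is that of $H_\kappa$.

For fixed $\kappa$, the pairs $(\gamma,\kappa)$ just described correspond bijectively to the stable classes $\gamma_H$ in $H_\kappa(F)$ that meet $t_{p_0}C_{p_0}$ under the identity embedding. By the product formula and local transfer, $O^\kappa_\gamma(f)=SO_{\gamma_H}(f^\kappa)$ [LS, Section 6.4]. The lemma follows. ∎

### 4.4 Spectral components

The function $f$ is supported on regular elliptic elements at $p_1$ and $p_2$. By Arthur's simple trace formula [Ar88, Theorem 7.1], $I^M(f)$ equals the discrete part of the spectral side. This converges absolutely [Mü].

We isolate one component by the usual argument. Let $f^V$ be the image of a spherical function on $G^*$, and apply to $f_\infty$ the multipliers of $G^*$. Both operations commute with transfer.

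By (4.2) and induction, $I^M$ and $ST^M$ are then given by finite atomic measures. These measures live on a locally compact space of Hermitian infinitesimal characters and Satake parameters for $G^*$, with bounded real parts. The Stone–Weierstrass theorem shows that they are uniquely determined. Hence (4.2) holds atom by atom, and each atom of $ST^M$ is stable in $f_\infty$.

Consider the atom with infinitesimal character $(\Lambda,\rho)$ and Satake parameters $c=(c_v)$. Write $I^M_c(f_V)$ and $\Xi^M(f_V)$ for the corresponding components of $I^M$ and $ST^M$. They are virtual characters of $M(F_\infty)$ with complex coefficients.

Since $\rho$ is regular, proper Levi subgroups do not contribute [Ar89, Section 3]. Thus
$$I^M_c(f_V)=\sum_\Pi m_{disc}(\Pi)\,\operatorname{tr}\Pi_V(f_V)\,\Theta_{\Pi_\infty},\tag{4.3}$$
a finite sum over the discrete automorphic representations with these invariants. By Lemma 4.1, its coefficients lie in $\mathcal O$.

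## 5. The smallest auxiliary group

For $M=J$, formula (4.2) reads $I^J=ST^J$. We compute the component (4.3) modulo $\mathfrak m$.

### 5.1 Rigidity of the parameter

**Lemma 5.1.** *Let $\Pi'$ be a discrete automorphic representation of $J$ whose Satake parameters map to $c$. Then $\Pi'$ comes from some $\Pi^+(\varphi')$ as in Section 3.4, and there is $w\in W$ such that:*

*(i) $\widehat L'=w\widehat L$, and $\varphi'=w\varphi$ on $W_{E'}$;*

*(ii) the dihedral components are induced from $E$;*

*(iii) if $L'=L$, then $\varphi'$ takes values in $\mathcal L$ and $w\xi$ is fixed by $\theta$;*

*(iv) if $\varphi'=\varphi$ on $W_{E'}$, then $\varphi'$ is conjugate to $\varphi$ under $Z(\widehat L)$.*

*Proof.* The identity component of the closure of $\varphi(W_F)$ is a torus in $Z(\widehat L)^\theta$ containing $\xi(U(1))$. Its centralizer is $\widehat L$. We will use the density of Frobenius classes in compact quotients of $W_F$.

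*The group $L'$.* Choose $v\notin V$, split in $E'$, such that $t=\varphi(\mathrm{Fr}_v)$ has centralizer $\widehat L$. The Satake parameter of $\Pi'_v$ is $w(q_v^{\rho_L}t)$ for some $w\in W$. Put $\widehat L'=w\widehat L\cap\widehat J$, the centralizer of $wt$ in $\widehat J$.

The unitary representation $\Pi'_v$ is irreducibly induced from a unitary spherical representation of $L'$ [BM]. Boundedness of its spherical function places $w\rho_L$ in the convex hull of $W_{L'}\rho_{L'}$. Since $\Phi_{L'}\subset w\Phi_L$, comparing lengths forces $\widehat L'=w\widehat L$.

Now apply Lemma 3.1 in each simple factor of $\widehat G$, and count the roots in components of rank greater than one. We find that $L'$ is obtained from $J$ by omitting factors $PGL(2)$ defined over $F$. The representation $\Pi'_v$ is trivial on $L'_{sc}(F_v)$, so $\Pi'$ is trivial on $L'_{sc}(\mathbb A)$ by strong approximation. On each omitted factor it is infinite-dimensional, and so comes from a cuspidal representation $\tau$ of $GL(2)$.

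*The representations $\tau$ are dihedral.* If $v\notin V$ has Frobenius $\iota$, then
$$c_v^2=q_v^{2\rho_L}\,\xi(-1)=(2\rho_L)(-q_v),$$
because $(2\rho)(-1)=1$ in $\widehat G$. So the ratio $r_v$ of the Satake eigenvalues of $\tau_v$ has square an integral power of $-q_v$.

Suppose that $\tau$ is not dihedral. Then $\operatorname{Ad}\tau$ is cuspidal on $GL(3)$, and $q_v^{-1}<|r_v|^2<q_v$ [GJ]. Thus $r_v=\pm1$, and the Hecke eigenvalue $a_v$ of $\operatorname{Ad}\tau$ satisfies $a_v^2=2a_v+3$.

A cuspidal representation of $GL(3)$ has no quadratic self-twist. By Rankin–Selberg theory, $a_v$ has mean 0 and $a_v^2$ has mean 1 over the places with Frobenius $\iota$. This is a contradiction. Hence $\Pi'$ comes from some $\Pi^+(\varphi')$.

*Comparison with $\varphi$.* Let $\mathcal W$ be the closure of $(\varphi,\varphi')(W_F)$. It is a compact Lie group whose identity component $\mathcal W^0$ is a torus. Taking compact parts of Satake parameters, we see that $\varphi(x)$ and $\varphi'(x)$ are $\widehat G$-conjugate for every $x\in\mathcal W$. In particular both maps are injective on $\mathcal W^0$. So each $x$ acts on $\mathcal W^0$ by the sign $\epsilon(x)$.

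The centralizer of $\widehat L'_{der}$ in $\widehat J$ is connected, with maximal torus $Z(\widehat L')$. Conjugating in it, we arrange that $\varphi'(\mathcal W^0)\subset Z(\widehat L')$. A topological generator of $\mathcal W^0$ provides a new $w\in W$ with $\varphi'=w\varphi$ on $\mathcal W^0$. The centralizer $w\widehat L$ of this torus contains $\widehat L'$, and so equals it.

The root of an omitted factor is nontrivial on $\varphi'(\mathcal W^0)$. Therefore $\varphi'(x)$ multiplies that root by $\epsilon(x)$. This proves (ii) and the first assertion of (iii). The second follows because elements over $\theta$ centralize $\mathcal W^0$.

For $x\in W_{E'}$ we now have $\varphi'(x)\in Z(\widehat L')$. The coset $x\mathcal W^0$ is covered by the finitely many closed sets on which $\varphi'=w_1\varphi$, for $w_1\in W$. One of them has an interior point. Its $w_1$ agrees with $w$ on $\varphi(\mathcal W^0)$, so lies in $wW_L$. Hence $\varphi'(x)=w\varphi(x)$, which is (i).

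*Proof of (iv).* Write $\varphi'=a\varphi$, where $a$ is a cocycle of $\Omega$ in $Z(\widehat L)$. Since $\iota$ acts by inversion, we may assume $a(\iota)=1$. The cocycle relations then give $a(\theta)\in S$.

Choose $v\notin V$ with Frobenius $\theta$ such that $\varphi(\mathrm{Fr}_v)^2$ has centralizer $\widehat L$. The elements $c_v$ and $a(\theta)c_v$ are conjugate and have the same square, whose centralizer is $\widehat T$. So $a(\theta)=g\,\theta(g)^{-1}$ with $g\in\widehat T$. Every $\theta$-fixed simple root is then trivial on $a(\theta)$.

The simple roots outside $\widehat L$ are coordinates on $Z(\widehat L)$, permuted by $\theta$. It follows that $a(\theta)=b\,\theta(b)^{-1}$ with $b\in Z(\widehat L)$ and $b^2=1$. Thus $a$ is a coboundary. ∎

### 5.2 The component for $J$

**Lemma 5.2.** *If $f_V$ is admissible for $J$, then $\Xi^J(f_V)\equiv\Theta^J$.*

*Proof.* We first need a character formula. Let $\tau$ be the representation of $GL(2,F_v)$ induced from a unitary character $\chi$ of $E_v^\times$, with $v$ odd. Let $\delta$ be regular and topologically unipotent. Then
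$$\Theta_\tau(\delta)\equiv\begin{cases}\chi(\delta)+\chi(\bar\delta)&\text{if }\delta\in E_v^\times,\\0&\text{if the torus of }\delta\text{ is not isomorphic to }E_v^\times.\end{cases}\tag{5.1}$$

For split $v$ this is the formula for a principal series character. Otherwise $\tau$ splits as $\tau^+\oplus\tau^-$ on a subgroup of index two. By [LL, Section 2], $\Theta_{\tau^+}-\Theta_{\tau^-}$ is the right side of (5.1), multiplied by a fourth root of unity and a half-integral power of $q_v$. Since $\Theta_{\tau^-}(\delta)$ is an algebraic integer, (5.1) follows.

By Lemma 3.2, the twist class of $\Pi^+(\varphi)$ contributes to (4.3) its full restriction to $J_1(\mathbb A)$, once. Its spherical vectors outside $V$ form a line. For $v\in V$ and $t\in t_vC_v$, formula (5.1) gives
$$\sum_{e\in\mathcal E_v(J)}\Theta_{\Pi^+(\varphi)_v}(e(t))\equiv\sum_{\xi'}\eta_v(\xi'(t)).$$
Here $\xi'$ runs once over the elements of $W\xi$ that define homomorphisms $T_v\to U_E$ over $F_v$. At $p_0$ it runs only over $W_J\xi$.

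To see this, note that $W_J/W_L$ consists of the sign changes of the $\beta_i$. The conjugates of $\xi$ belonging to $e$ are defined over $F_v$ exactly when the torus in each of those factors is $E_v^\times$. The characters coming from $\varphi_0$ are trivial on $T_v^+$.

By (4.1), only $\xi'=\xi$ survives integration against $\eta_v(\xi(t))^{-1}$. So this twist class contributes $\Theta^J$ modulo $\mathfrak m$.

Now consider any other contribution, with $\varphi'$, $L'$ and $w$ as in Lemma 5.1. Since $I^J=ST^J$, we may first average $f_{p_0}$ over conjugation by $J^+(F_{p_0})$. This changes no trace on a full restriction, and it makes the traces on the constituents of a restriction equal.

Suppose $L'\ne L$. Then some $A_1$ factor of $L$ carries a representation induced from $E$. At $p_0$, where $E$ splits, this is a principal series. The torus $T_{p_0}$ is elliptic in that factor, so all these traces vanish.

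Suppose $L'=L$. By Lemma 3.2(ii) the contribution is again a full restriction. Since $\varphi_0$ is unramified at $p_0$, Lemma 5.1(i) and (5.1) show that its character on $t_{p_0}C_{p_0}$ is congruent to
$$\sum_{\xi'\in W_Jw\xi}\eta_{p_0}\circ\xi'.$$
By (4.1) the trace lies in $\mathfrak m$ unless $w\in W_J$. In that case we may conjugate $\varphi'$ in $\widehat J$ so that $\varphi'=\varphi$ on $W_{E'}$. Lemma 5.1(iv) then returns us to the twist class of $\Pi^+(\varphi)$. All the remaining factors are integral, so the lemma follows. ∎

## 6. A congruence and its application

### 6.1 The congruence

**Proposition 6.1.** *For every auxiliary group $M$ and every admissible $f_V$, the virtual character $|S/R|\,\Xi^M(f_V)$ has coefficients in $\mathcal O$, and*
$$|S/R|\,\Xi^M(f_V)\equiv\Theta^M .$$

*Proof.* We use induction on $|S/R|$. The case $R=S$ is Lemma 5.2. Otherwise (4.2) gives
$$|S/R|\,\Xi^M(f_V)=|S/R|\,I^M_c(f_V)-\sum_{1\ne\kappa\in S/R}\mathrm{Trans}\big(|S/R_\kappa|\,\Xi^{H_\kappa}(f^\kappa_V)\big).$$
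The first term is congruent to zero, because $|S/R|$ is even and (4.3) is integral. By Lemma 4.1, the inductive hypothesis and (3.1), each term of the sum is congruent to $\Theta^M$. The number of these terms is $|S/R|-1$, which is odd. ∎

### 6.2 Application to compact quotients

**Theorem 6.2.** *Every irreducible constituent $\pi$ of $A(\nu)$ with odd multiplicity occurs in $L^2(\Gamma\backslash G(\mathbb R))$ for some cocompact arithmetic lattice $\Gamma$.*

*Proof.* By [Ko, Proposition 2.6], there is an inner form $G'$ of $G^*$ that is $G$ at $\infty_1$, compact at $\infty_2$, and quasi-split at all finite places other than $p_1$. The global obstruction is cancelled by the choice of the class at $p_1$. The group $G'$ is anisotropic over $F$.

Let $f_V^*$ be admissible for $G^*$. At the finite places other than $p_1$, use the same functions on $G'$ as on $G^*$. The torus $T$ is elliptic at $p_1$, so it transfers to $G'$ there. Choose $f_{p_1}$ on $G'$, supported on the corresponding regular elements, with the same stable orbital integrals as $f_{p_1}^*$ and with orbital integrals constant on stable classes.

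For a contributing $\gamma$, every nontrivial global $\kappa$ remains nontrivial at $p_1$, since the centralizer of $\gamma$ is anisotropic there. So only $\kappa=1$ survives in the trace formula for $G'$. The trace of $f$ on $L^2(G'(F)\backslash G'(\mathbb A))$ is therefore $ST^{G^*}(f^*)$, where $f^*_\infty$ is a transfer of $f_\infty$.

Take the component of Section 4.4, and apply Proposition 6.1 and Lemma 3.3:
$$|S|\sum_\Pi m(\Pi)\,\operatorname{tr}\Pi_V(f_V)\,\Theta_{\Pi_\infty}\equiv\Theta^G\equiv A(\nu)\otimes\mathbf 1 .$$
The coefficient of $\pi\otimes\mathbf 1$ on the right is a unit. So some automorphic representation $\Pi$ of $G'$ has $\Pi_\infty=\pi\otimes\mathbf 1$.

Choose a compact open subgroup fixing a nonzero vector in its finite part. The quotient of $G'(F)\backslash G'(\mathbb A)$ by this subgroup and by $G'(F_{\infty_2})$ is a finite union of spaces $\Gamma\backslash G(\mathbb R)$, with $\Gamma$ arithmetic and cocompact. The representation $\pi$ occurs in $L^2$ of one of them. ∎

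By Proposition 2.4, a discrete series representation has multiplicity one in its packet. With the reduction in Section 2.1 we conclude:

**Theorem 6.3.** *Let $G_0/H_0$ be a symmetric space of a connected semisimple linear Lie group. Every irreducible subrepresentation of $L^2(G_0/H_0)$ is a subrepresentation of $L^2(\Gamma\backslash G_0)$ for some cocompact arithmetic lattice $\Gamma\subset G_0$.*
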